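\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Stability and Morse index of minimal surfaces in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete nonorientable minimal surface in $\R^4$ is never stable. No assumption is made on its topology, curvature or area growth. We also show that a complete minimal surface in $\R^4$ with finite genus and countably many ends has finite Morse index if and only if it is holomorphic or has finite total curvature, and we give lower bounds for the index. As a further application we show that a simply connected conformally flat four-manifold of positive scalar curvature contains no closed stable minimal surface of any genus. The proofs use almost holomorphic sections as variations, following an idea of Fraser and Schoen \cite{FS}, but they do not require stability of any covering.
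\end{abstract}

\maketitle

\section{Introduction}

The second variation of area is well understood for complete minimal surfaces in $\R^3$. A stable orientable surface is a plane \cite{dCP}, \cite{FCS}, \cite{P}. There is no stable nonorientable surface: this was proved by Ross \cite{Ross} for finite total curvature and by Ros \cite{Ros} in general. Finally, an orientable surface has finite Morse index exactly when it has finite total curvature, by a theorem of Fischer-Colbrie \cite{FC}.

In $\R^4$ every curve which is holomorphic for a constant orthogonal complex structure is stable. Micallef \cite{Mi} showed that these are the only complete oriented parabolic stable surfaces; see \cite{EFM} for a recent application. In higher codimension, Fraser and Schoen \cite{FS} proved that a genus one surface of finite total curvature is holomorphic if all of its finite coverings are stable. This has been extended by Sagman-Thalmaier \cite{ST} and, to every genus, by Li-Wang \cite{LW}.

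None of these results in higher codimension applies to a stable nonorientable surface. Micallef's variations use the rotation of the normal plane by a right angle, which is then defined only up to sign. Nor can one pass to the orientable double cover, since stability need not lift to it. Indeed flat tori contain closed stable nonorientable surfaces (see \cite{Ros}). There are many complete nonorientable minimal surfaces in $\R^4$, beginning with the M\"obius band of de Oliveira \cite{O}, and as far as we know it has been open whether any of them is stable, even among those of finite total curvature. Our first theorem settles this question.

\begin{theorem}\label{thm:A}
Every complete nonorientable minimal surface in $\R^4$ is unstable.
\end{theorem}

We next consider the index. Finite total curvature implies finite index in $\R^4$ (see Cheng-Tysk \cite{CT}), but the graph of any transcendental entire function shows that the converse fails. We prove that, under a topological restriction, holomorphic curves are the only exceptions.

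\begin{theorem}\label{thm:B}
Let $\Sigma$ be a complete minimal surface in $\R^4$, orientable or not, with finite genus and at most countably many ends. Then $\Sigma$ has finite index if and only if it is holomorphic for a constant orthogonal complex structure or has finite total curvature.
\end{theorem}

In particular this applies to all surfaces of finite topology. We do not know whether the topological restriction can be removed. The proofs also give explicit bounds, the first two of which hold for arbitrary topology.

\begin{theorem}\label{thm:C}
Let $\Sigma$ be a complete minimal surface in $\R^4$ which is not holomorphic for any constant orthogonal complex structure, and suppose that its index $I$ is finite.
\begin{enumerate}
\item[(i)] No point of $\R^4$ has more than $2I$ preimages in $\Sigma$.
\item[(ii)] $\Sigma$ has at most $2I+2$ annular ends, and each of them has finite total curvature.
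\item[(iii)] If $\Sigma$ has finite total curvature, ends of multiplicities $m_1,\dots,m_e$, and normal curvature $K^\perp$, then
\[
I\ \geq\ \frac12\sum_{l=1}^e(m_l+1)+\frac1{4\pi}\left|\int_\Sigma K^\perp\,da\right|-1 .
\]
\end{enumerate}
\end{theorem}

Equality holds in (iii) for the catenoid and for Enneper's surface. In $\R^3$ there are stronger bounds, due to Chodosh-Maximo \cite{CM}, which also involve the genus.

The same method applies in curved spaces. In a manifold of positive isotropic curvature (PIC), minimal spheres are unstable \cite{MM}, while a surface of positive genus is in general only known to become unstable on a finite covering \cite{F}, \cite{FS}, \cite{LW}. A conformally flat four-manifold is PIC exactly when its scalar curvature is positive. In this case we show that no covering is needed.

\begin{theorem}\label{thm:D}
Let $(M^4,g)$ be simply connected and locally conformally flat, with positive scalar curvature. Then every closed immersed minimal surface in $M$, orientable or not, is unstable.
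\end{theorem}

Lawson and Simons \cite{LS} conjectured that a closed simply connected $1/4$-pinched manifold contains no stable minimal submanifold. Franz and Trinca \cite{FT} proved this for $\delta$-pinched conformal $n$-spheres and submanifolds of dimension $2\leq k\leq n-\delta^{-1}$, which for surfaces in dimension four requires $\delta\geq 1/2$. Theorem \ref{thm:D} gives the conjecture for immersed surfaces in all conformal four-spheres, with no pinching. Simple connectivity is needed, as $\R P^2\subset\R P^4$ shows. For recent results on surfaces of low index in the round four-sphere see \cite{BK} and \cite{CLW}.

The idea that we take from \cite{FS} is that the variations need only be almost holomorphic: on such sections stability already forces the second fundamental form term to be small. In \cite{FS} the sections are built on large coverings. Here we use quaternion valued functions $u$ on the surface itself, for which the Cauchy-Riemann operator $D$ makes sense without an orientation. Each $u$ gives four variations whose second variations add up to $2\int|Du|^2$. There is a second identity of this kind, with a weight which vanishes at any chosen point. It allows $u$ to have a pole there, and a duality argument then shows that one of the two identities can always be used.

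Summing the second variation over a family of fields goes back to \cite{LS}, \cite{Mi} and \cite{Ros}, and a pole is cancelled against the zero of a normal field in \cite{LW}. The duality is that of H\"ormander's $L^2$ method, and the quaternionic notation is that of \cite{BFLPP}.

\section{The second variation in quaternionic form}\label{section:variation}

Surfaces are connected, immersed and without boundary. We identify $\R^4$ with the quaternions $\HH$, with $\ip pq=\re(\bar pq)$, so that $\ip{pq}s=\ip q{\bar ps}=\ip p{s\bar q}$. Sums over $v$ always run over $\{1,\qi,\qj,\qk\}$. Since $\sum_v\bar vpv=4\re p$, we have
\begin{equation}\label{eq:average}
\sum_v\ip{pvy}{qvz}=4\ip pq\ip yz .
\end{equation}
All dimensions are real unless stated otherwise.

Let $f:\Sigma\to\HH$ be an immersion and let $e_1,e_2$ be a local orthonormal tangent frame, regarded as a pair of quaternions. The derivative of $u:\Sigma\to\HH$ along $e_b$ is written $u_b$, and $\dv u=\sum_b\ip{u_b}{e_b}$. We define
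\[
Du=\bar e_1u_1+\bar e_2u_2,\qquad D'w=e_1w_1+e_2w_2 .
\]
These operators are elliptic. They do not depend on the frame, so they are globally defined whether or not $\Sigma$ is orientable. We note that
\begin{equation}\label{eq:div}
\dv(u\bar w)=\ip{Du}w+\ip u{D'w}.
\end{equation}

Until Section \ref{section:pic} we assume that $f$ is minimal. Then (\ref{eq:div}) gives
\begin{equation}\label{eq:adjoint}
\int_\Sigma\ip{Du}w\,da=-\int_\Sigma\ip u{D'w}\,da
\end{equation}
if $u$ or $w$ has compact support. In isothermal coordinates the coefficients of $D$ and $D'$ are real analytic, and hence so are the solutions of $Du=0$ and $D'w=0$.

\subsection{The Gauss maps}
On an oriented open set put $N=e_2\bar e_1$ and $R=\bar e_1e_2$. These are unit imaginary quaternions which depend only on the oriented tangent plane, and they change sign with the orientation. If $J$ is the rotation of the tangent plane by a right angle, then $df\circ J=N\,df=df\,R$. It follows that
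\begin{equation}\label{eq:forms}
\begin{gathered}
Du=\bar e_1(u_1-Nu_2),\\
d\bar f\wedge du=R\,Du\;da,\qquad df\wedge dw=-N\,D'w\;da .
\end{gathered}
\end{equation}
Minimality means that $df\circ J$ is closed; that is, $dN\wedge df=0$. Conjugating this and using $\bar e_bN=R\bar e_b$, we obtain
\begin{equation}\label{eq:DN}
DN=0,\qquad D(Nu)=R\,Du .
\end{equation}
In particular $N_1=NN_2$, so $N$ is a meromorphic function for a suitable orientation of $\mathbb S^2$.

Replacing $f$ by the congruent immersion $\bar f$ exchanges $D$ with $D'$ and replaces $(N,R)$ by $(-R,-N)$. Thus each statement below has a \emph{mirror} statement. For example $R$ is also meromorphic. We recall that the absolute Jacobians of $N$ and $R$ are the two functions $-K\pm K^\perp$, where $K$ is the Gauss curvature.

The orthogonal complex structures on $\HH$ are the left and right multiplications by unit imaginary quaternions. Hence $\Sigma$ is holomorphic for one of them exactly when it is orientable and $N$ or $R$ is constant. In every other case we call $\Sigma$ \emph{nonholomorphic}, and then $dN$ and $dR$ have rank two outside a closed discrete set. This includes all nonorientable surfaces, since on the orientable double cover $N$ and $R$ change sign under the deck transformation and so are not constant.

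\subsection{Two trace identities}
For $X:\Sigma\to\HH$ set
\[
\alpha(X)=\ip{X_1}{e_1}-\ip{X_2}{e_2},\qquad \beta(X)=\ip{X_1}{e_2}+\ip{X_2}{e_1},
\]
and
\[
q(X,Y)=\ip{X_1}{Y_1}+\ip{X_2}{Y_2}-\alpha(X)\alpha(Y)-\beta(X)\beta(Y).
\]
The second derivative of the area element of $f+tX$ at $t=0$ is $q(X,X)\,da$. Thus the second variation of area is the form
\[
Q(X,Y)=\int_\Sigma q(X,Y)\,da .
\]
Because $f$ is minimal, $Q$ depends only on the normal parts of $X$ and $Y$. The index $\ind\Sigma$ is the supremum of the dimensions of the subspaces of $C_c^\infty(\Sigma,\HH)$ on which $Q$ is negative definite, and $\Sigma$ is stable if the index is zero.

\begin{lemma}\label{lemma:trace}
Let $y$ be either the constant $1$ or the function $f-x_0$, where $x_0\in\HH$, and let $u\in C_c^\infty(\Sigma,\HH)$.
\begin{enumerate}
\item[(a)] We have
\[
\sum_vQ(uvy,uvy)=2\int_\Sigma|y|^2|Du|^2\,da .
\]
\item[(b)] Let $w$ be smooth with compact support in an oriented disk, let $z\in\HH$, and let $\tau_z$ be the real one-form $\ip z{y\,dR}$. Then
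\[
\Big|\sum_vQ(uvy,wvz)-4\int_\Sigma\tau_z\wedge\ip{du}w\Big|\leq4|z|\int_\Sigma|y|\,|Du|\,|Dw|\,da .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first compute at a point, treating $y$ and $z$ as constants. Let $P_u=\bar u_1e_1-\bar u_2e_2$. Since $e_1R=e_2$ and $e_2R=-e_1$, we have
\[
\alpha(uvy)=\ip v{P_u\bar y},\qquad\beta(uvy)=\ip v{P_uR\bar y}.
\]
For any quaternion $m$ we have $m+Rm\bar R=2\re m+2\ip mR R$. We apply this with $m=\bar zy$ and put $\theta=\ip z{yR}=-\ip mR$. The result is
\[
\sum_v\big(\alpha(uvy)\alpha(wvz)+\beta(uvy)\beta(wvz)\big)=2\ip yz\ip{P_u}{P_w}-2\theta\ip{P_u}{P_wR}.
\]
Since $\overline{Du}=\bar u_1e_1+\bar u_2e_2$, expanding the products gives
\begin{align*}
\ip{P_u}{P_w}&=2\ip{u_1}{w_1}+2\ip{u_2}{w_2}-\ip{Du}{Dw},\\
\ip{P_u}{P_wR}&=2\ip{u_1}{w_2}-2\ip{u_2}{w_1}+\ip{\overline{Du}}{\overline{Dw}\,R}.
\end{align*}
Together with (\ref{eq:average}) these imply
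\begin{equation}\label{eq:frozen}
\begin{split}
\sum_vq(uvy,wvz)={}&2\ip yz\ip{Du}{Dw}+2\theta\ip{\overline{Du}}{\overline{Dw}\,R}\\
&+4\theta\big(\ip{u_1}{w_2}-\ip{u_2}{w_1}\big).
\end{split}
\end{equation}

Now let $\lambda=0$ if $y=1$ and $\lambda=1$ if $y=f-x_0$. The derivative of $uvy$ along $e_b$ is $u_bvy+\lambda uve_b$. Left multiplication by $uv$ is a multiple of the identity plus a skew map, so the second term does not contribute to $\alpha$ or $\beta$. Its contribution to $q$ is therefore given by (\ref{eq:average}).

For (a) we take $w=u$ and $z=y$, so that $\theta=0$. The additional terms are $\lambda\big(8\sum_b\ip u{u_b}\ip{e_b}y+8|u|^2\big)$, and so
\begin{equation}\label{eq:pointwise}
\sum_vq(uvy,uvy)=2|y|^2|Du|^2+4\lambda\dv(|u|^2y).
\end{equation}
This identity holds for any immersion. For a minimal immersion the last term has integral zero, which proves (a).

For (b) the additional term is $4\lambda\ip u{\nabla_{z^\top}w}$, where $z^\top$ is the tangential part of the constant vector $z$. Since $z^\top$ is divergence free, its integral is $-4\lambda\int\ip{\nabla_{z^\top}u}w\,da$. By Stokes' theorem the integral of the last term of (\ref{eq:frozen}) is $4\int d\theta\wedge\ip{du}w$. We have
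\[
d\theta(e_1)=\tau_z(e_1)+\lambda\ip z{e_2},\qquad d\theta(e_2)=\tau_z(e_2)-\lambda\ip z{e_1},
\]
so this integral equals
\[
4\int_\Sigma\tau_z\wedge\ip{du}w+4\lambda\int_\Sigma\ip{\nabla_{z^\top}u}w\,da .
\]
The terms containing $\lambda$ cancel. The first two terms of (\ref{eq:frozen}) are together bounded by $4|z||y||Du||Dw|$, and (b) follows.
\end{proof}

\section{Almost holomorphic sections}\label{section:sections}

In this section $\Sigma$ is nonholomorphic and has finite index $I$. Choose $\varphi_1,\dots,\varphi_I\in C_c^\infty(\Sigma,\HH)$ with $Q(\varphi_i,\varphi_j)=-\delta_{ij}$. By the definition of the index, $Q$ is nonnegative on the $Q$-orthogonal complement of their span. This means that the form
\[
Q^+(X,Y)=Q(X,Y)+\sum_{i=1}^IQ(X,\varphi_i)Q(Y,\varphi_i)
\]
is positive semidefinite on $C_c^\infty(\Sigma,\HH)$.

For $y$ as in Lemma \ref{lemma:trace}, let $\Lambda_yu\in\R^{4I}$ be the vector with entries $Q(uvy,\varphi_i)$. Integrating by parts, we can write each entry as $\int\ip u\psi\,da$, where $\psi$ is smooth and supported in the support of $\varphi_i$. Let $\Psi_y$ be the span of these functions $\psi$, so that $\dim\Psi_y\leq4I$. If $\Sigma$ is stable then $\Lambda_y=0$ and $\Psi_y=\{0\}$.

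Let $U_y$ be the set where $y\neq0$ and $dR$ has rank two. Its complement is closed and discrete, so $U_y$ is open, connected and dense. The next proposition says that an almost holomorphic function is almost constant. It plays the part of the estimate on the second fundamental form in \cite[Section 3]{FS}.

\begin{proposition}\label{prop:estimate}
Suppose that $\eta\in C_c^\infty(U_y,\HH)$ and $\int\eta\,da=0$. There is a constant $C$ such that
\begin{equation}\label{eq:estimate}
\Big|\int_\Sigma\ip u\eta\,da\Big|\leq C\big(\|y\,Du\|_{L^2}+|\Lambda_yu|\big)
\end{equation}
for all compactly supported Lipschitz functions $u:\Sigma\to\HH$.
\end{proposition}

\begin{proof}
By approximation we may take $u$ to be smooth. Let $E(u)$ denote the quantity in parentheses. By Lemma \ref{lemma:trace}(a),
\[
\sum_vQ^+(uvy,uvy)=2\|y\,Du\|^2_{L^2}+|\Lambda_yu|^2\leq2E(u)^2 .
\]
Each term on the left is nonnegative. The Schwarz inequality for $Q^+$ therefore gives $|Q(uvy,Y)|\leq C_YE(u)$ for each $v$ and each fixed $Y\in C_c^\infty(\Sigma,\HH)$. By Lemma \ref{lemma:trace}(b) it follows that
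\begin{equation}\label{eq:tau}
\Big|\int_\Sigma\tau_z\wedge\ip{du}w\Big|\leq C_{z,w}E(u)
\end{equation}
for any $z\in\HH$ and any smooth $w$ supported in a coordinate disk $B\subset U_y$.

On $B$ the map $y\,dR$ is injective, so the four forms $\tau_1,\tau_\qi,\tau_\qj,\tau_\qk$ span the cotangent space at each point. Any smooth real one-form $\gamma$ on $B$ is a combination of them with smooth coefficients. Absorbing the coefficients into $w$, we see that (\ref{eq:tau}) holds with $\gamma$ in place of $\tau_z$.

If $\eta$ is supported in $B$ and has integral zero, then $\eta\,da=d(w'\,ds+w''\,dt)$, where $s,t$ are coordinates and $w',w''\in C_c^\infty(B,\HH)$. Hence
\[
\int\ip u\eta\,da=\int ds\wedge\ip{du}{w'}+\int dt\wedge\ip{du}{w''},
\]
and (\ref{eq:estimate}) follows. Since $U_y$ is connected, a general $\eta$ is a finite sum of functions of this kind.
\end{proof}

\begin{definition}
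A solution $u$ of $Du=0$ on $\Sigma$ is \emph{approximable} if there are compactly supported Lipschitz functions $u^{(j)}$ such that $\|Du^{(j)}\|_{L^2}\to0$ and, on each compact set, $u^{(j)}=u$ for large $j$. We use the same term for $D'$.
\end{definition}

The approximable solutions form a vector space. For a real function $\chi$ and a solution $u$ we have $|D(\chi u)|=|\nabla\chi||u|$, so approximability can be checked with cut-off functions.

\begin{lemma}\label{lemma:dimension}
Let $\mathcal V$ be a space of approximable solutions of $Du=0$, or of $D'w=0$. Then $\dim\mathcal V\leq4I+4$. If $\mathcal V$ contains no nonzero constant, then $\dim\mathcal V\leq4I$.
\end{lemma}

\begin{proof}
By symmetry we may consider $D$. Take $y=1$ and suppose that $u\in\mathcal V$ and $\Lambda_1u=0$. We apply (\ref{eq:estimate}) to $u^{(j)}$ and let $j\to\infty$. This gives $\int\ip u\eta\,da=0$ for all $\eta\in C_c^\infty(U_1,\HH)$ of integral zero, so $u$ is constant. Thus the kernel of $\Lambda_1:\mathcal V\to\R^{4I}$ consists of constants.
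\end{proof}

The dual form of Proposition \ref{prop:estimate} is an existence theorem.

\begin{lemma}\label{lemma:solve}
Suppose that $\eta\in C_c^\infty(U_y,\HH)$ and $\int\eta\,da=0$. Then there is a smooth function $w:\Sigma\to\HH$ with
\[
w/|y|\in L^2(\Sigma),\qquad D'w+\eta\in\Psi_y .
\]
\end{lemma}

\begin{proof}
By (\ref{eq:estimate}), the map $(|y|Du,\Lambda_yu)\mapsto\int\ip u\eta\,da$ is a well defined bounded functional on a subspace of $L^2(\Sigma,\HH)\oplus\R^{4I}$. Hence there are $h\in L^2$ and $\psi\in\Psi_y$ such that
\[
\int\ip u\eta\,da=\int\ip{Du}{|y|h}\,da+\int\ip u\psi\,da
\]
for all $u\in C_c^\infty(\Sigma,\HH)$. By (\ref{eq:adjoint}), $w=|y|h$ is a weak solution of $D'w+\eta=\psi$. It is smooth by ellipticity.
\end{proof}

\section{Complete minimal surfaces in $\R^4$}\label{section:complete}

We now assume in addition that $\Sigma$ is complete. Fix $p_0\in\Sigma$ and let $r=1+\dist(p_0,\cdot)$. We will use the compactly supported functions
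\[
\chi_j=\min\{1,\max\{0,2-r/j\}\}.
\]
The gradient of $\chi_j$ is supported where $j\leq r\leq2j$, and there $|\nabla\chi_j|\leq1/j\leq2/r$.

We also recall that an intrinsic ball of radius $s$ has area at least $\pi s^2$. This follows by integrating $\Delta|f-f(p)|^2=4$ over balls centered at $p$. In particular
\begin{equation}\label{eq:area}
\int_\Sigma r^{-2}\,da=\infty ,
\end{equation}
and every end has infinite area.

\subsection{Instability}
We first prove Theorem \ref{thm:A}, in the following stronger form.

\begin{theorem}\label{thm:multiplicity}
Let $\Sigma$ be complete and nonholomorphic with finite index $I$. If $p_1,\dots,p_\mu$ are distinct points with the same image under $f$, then $\mu\leq2I$.
\end{theorem}

\begin{proof}
Take $p_0=p_1$ and $y=f-f(p_1)$, so that $|y|\leq r$. Consider the space
\[
\mathcal W=\{W\in C^\infty(\Sigma,\HH):\ W/r\in L^2,\ D'W\in\Psi_y\}.
\]
If $W\in\mathcal W$ and $D'W=0$, then
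\[
\|D'(\chi_jW)\|^2_{L^2}\leq4\int_{\{r\geq j\}}r^{-2}|W|^2\,da\to0,
\]
so $W$ is approximable. By (\ref{eq:area}), $\mathcal W$ contains no nonzero constant. Lemma \ref{lemma:dimension} shows that the kernel of $D'$ on $\mathcal W$ has dimension at most $4I$. Since $\dim\Psi_y\leq4I$, we have
\begin{equation}\label{eq:dimW}
\dim\mathcal W\leq8I .
\end{equation}

We claim that elements of $\mathcal W$ take arbitrary values at $p_1,\dots,p_\mu$. Let $c_1,\dots,c_\mu\in\HH$. Choose real functions $\zeta_l$, supported in small disjoint disks about the $p_l$, such that $\zeta_l=1$ near $p_l$ and $\nabla\zeta_l$ is supported in $U_y$. Put
\[
w_0=\sum_l\zeta_lc_l,\qquad\eta=D'w_0 .
\]
Then $\eta$ is supported in $U_y$, and it has integral zero by (\ref{eq:adjoint}) with $u$ constant. Let $w$ be given by Lemma \ref{lemma:solve}. Since $|y|\leq r$, the function $W=w+w_0$ belongs to $\mathcal W$.

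Now $w$ is continuous, $w/|y|$ is square integrable, and $|y|\leq\dist(p_l,\cdot)$. As $\dist(p_l,\cdot)^{-2}$ is not integrable near $p_l$, it follows that $w(p_l)=0$. Thus $W(p_l)=c_l$, which proves the claim. Therefore $\dim\mathcal W\geq4\mu$, and (\ref{eq:dimW}) completes the proof.
\end{proof}

This is Theorem \ref{thm:C}(i). A nonorientable surface is nonholomorphic, so taking $\mu=1$ shows that its index cannot be zero. This proves Theorem \ref{thm:A}.

\subsection{Annular ends}
An \emph{annular end} of $\Sigma$ is an end which is represented by a properly embedded copy of $\mathbb S^1\times[0,\infty)$. We now prove Theorem \ref{thm:C}(ii).

\begin{theorem}\label{thm:ends}
Let $\Sigma$ be complete and nonholomorphic with finite index $I$. Then each annular end is conformally a punctured disk and has finite total curvature, and there are at most $2I+2$ annular ends.
\end{theorem}

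\begin{proof}
Let $A$ represent an annular end. We orient $A$, and shrink it so that it is disjoint from the supports of the $\varphi_i$. Throughout the proof $y=1$.

\medskip\noindent
\emph{Step 1. After shrinking $A$ further, there are $u,w\in L^2(A,\HH)$, neither identically zero, with $Du=0$ and $D'w=0$.}

Choose a closed disk $B$ in the interior of $A$ on which $dN$ and $dR$ have rank two. Since $N$ is not constant on $B$, there is a smooth $\eta$ supported in $B$ with $\int\eta\,da=0$ and $\int\ip N\eta\,da\neq0$. Lemma \ref{lemma:solve} gives $w\in L^2(\Sigma)$ with $D'w=-\eta$ on $A$. If $w$ vanished on $A\setminus B$, then (\ref{eq:adjoint}) and (\ref{eq:DN}) would give
\[
\int\ip N\eta\,da=\int_A\ip{DN}w\,da=0 .
\]
So $w$ is not identically zero on the connected set $A\setminus B$. It is real analytic there, and hence does not vanish on any open subset. The mirror argument gives $u$. We now shrink $A$ so that it misses $B$.

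\medskip\noindent
\emph{Step 2. The end is conformally a punctured disk.}

Suppose that $Du=0$ and $D'w=0$. By (\ref{eq:forms}) the $\HH$-valued one-form
\[
\omega=\bar u\,df\,w
\]
is closed. The form $\omega\circ J=-\overline{(Nu)}\,df\,w$ is closed as well, because $D(Nu)=0$. Thus the four real components of $\omega$ are harmonic, and $|\omega|=\sqrt2\,|u||w|$.

For the functions of Step 1, $\omega$ is not identically zero and $\int_A|\omega|\,da<\infty$. Suppose that $A$ is conformally $\{1\leq|z|<\rho\}$ with $\rho<\infty$. Let $h\,dz$ be the $(1,0)$ part of a component of $\omega$, so that $h$ is holomorphic. For each integer $m$ the function $z^m$ is bounded on $A$. By Stokes' theorem, for large $j$,
\[
\Big|\int_{\partial A}z^mh\,dz\Big|=\Big|\int_Ad\chi_j\wedge z^mh\,dz\Big|\leq\frac{C_m}j\int_A|\omega|\,da .
\]
Letting $j\to\infty$, we see that all Laurent coefficients of $h$ vanish. Hence $\omega=0$, a contradiction.

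\medskip\noindent
\emph{Step 3. The end has finite total curvature.}

Constants solve both equations, so $df\,w$ is also a harmonic form. It is square integrable, which is a conformally invariant condition, and so it extends harmonically over the puncture. Thus $df\,w=dF$ for a nonconstant harmonic map $F$ from the full disk to $\HH$.

Away from the puncture we have $dF\circ J=N\,dF$. Therefore $F$ is a branched conformal minimal immersion, and $N$ is the first of its two Gauss maps. The oriented tangent plane of such an immersion extends smoothly over branch points, so $N$ extends smoothly over the puncture. The same argument applied to $\bar u\,df$ shows that $R$ extends. The Jacobians of $N$ and $R$ add up to $-2K$, so $\int_A|K|\,da<\infty$.

\medskip\noindent
\emph{Step 4. There are at most $2I+2$ annular ends.}

Let $A_1,\dots,A_e$ represent distinct annular ends and be disjoint. Choose real functions $\zeta_l$, supported in $A_l$ and equal to $1$ near the puncture, with $\nabla\zeta_l$ supported in $U_1$. Let $\mathcal W$ be the space of smooth functions
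\[
W=w+\sum_l\zeta_lc_l,\qquad w\in L^2,\quad c_l\in\HH,\quad D'W\in\Psi_1 .
\]
The ends have infinite area, so the $c_l$ are determined by $W$. By Lemma \ref{lemma:solve}, a vector $(c_l)$ occurs whenever $\eta=D'(\sum\zeta_lc_l)$ has integral zero. This is four linear conditions, so $\dim\mathcal W\geq4e-4$.

Suppose that $W\in\mathcal W$ and $D'W=0$. Let $\vartheta_j$ be logarithmic cut-off functions which vanish near the $e$ punctures, equal $1$ outside shrinking neighborhoods of them, and satisfy $\int|\nabla\vartheta_j|^2\,da\to0$. The functions
\[
W^{(j)}=\chi_jw+\vartheta_j\sum_l\zeta_lc_l
\]
have compact support, and for large $j$ we have $D'W^{(j)}=(\nabla\chi_j)w+(\nabla\vartheta_j)\sum\zeta_lc_l$. This tends to zero in $L^2$, so $W$ is approximable. By Lemma \ref{lemma:dimension},
\[
4e-4\leq\dim\mathcal W\leq\dim\Psi_1+4I+4\leq8I+4 . \qedhere
\]
\end{proof}

We recall the theorem of Chern and Osserman \cite{CO}. A complete oriented minimal surface of finite total curvature is conformally a closed surface, of genus $\gamma$ say, with finitely many punctures. The Gauss map extends holomorphically over the punctures, and
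\begin{equation}\label{eq:CO}
-\frac1{2\pi}\int K\,da=2\gamma-2+\sum_l(m_l+1),
\end{equation}
where the $m_l$ are the multiplicities of the ends.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Holomorphic curves are calibrated and hence stable. If $\Sigma$ has finite total curvature, then the normal bundle of $\Sigma$, or of its orientable double cover, extends with its connection over the punctures. The index form is conformally invariant and becomes the quadratic form of an elliptic operator on a closed surface, which is bounded below. So the index is finite.

Conversely, let $\Sigma$ be nonholomorphic with finite index. Its space of ends is compact, metrizable and countable, so the isolated ends are dense in it. Because the genus is finite, every isolated end is annular. By Theorem \ref{thm:ends} there are only finitely many isolated ends, and therefore there are no others. Each has finite total curvature, and hence so does $\Sigma$.
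\end{proof}

\subsection{Surfaces of finite total curvature}
Here the Riemann-Roch theorem supplies the sections directly.

\begin{proof}[Proof of Theorem \ref{thm:C}\,(iii)]
First suppose that $\Sigma$ is oriented. Let $d_+$ and $d_-$ be the absolute degrees of $N$ and $R$ on the compactified surface. The formula for their Jacobians and (\ref{eq:CO}) give
\begin{equation}\label{eq:degrees}
d_++d_-=2\gamma-2+\sum_l(m_l+1),\qquad|d_+-d_-|=\frac1{2\pi}\Big|\int_\Sigma K^\perp\,da\Big| .
\end{equation}

Consider the bundle $S=\{\sigma\in\HH:\ N\sigma=\sigma\qi\}$. It is a complex line bundle under right multiplication by $\mathbb C=\R+\R\qi$, and $\HH=S\oplus S\qj$. The orthogonal projection of a constant $c$ to $S$ is $\sigma_c=\frac12(c-Nc\,\qi)$, and $D\sigma_c=0$ by (\ref{eq:DN}). If $h$ is a complex function, then (\ref{eq:forms}) gives
\[
D(\sigma_ch)=\bar e_1\sigma_c(h_1-\qi h_2).
\]
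So $D$ defines a holomorphic structure on $S$, over $\Sigma$ with its conjugate complex structure. The holomorphic sections $\sigma_1$ and $\sigma_\qj$ have no common zero, and the map to $\mathbb CP^1$ which they define is $N$, under the standard identification of $\mathbb S^2$ with $\mathbb CP^1$. Thus $S$ extends over the punctures with degree $d_+$.

By the Riemann-Roch theorem, the holomorphic sections of the extended bundle form a space of complex dimension at least $d_++1-\gamma$. If $\sigma$ and $\sigma'$ are two such sections, then $u=\sigma+\sigma'\qj$ is a bounded solution of $Du=0$. Hence the bounded solutions have dimension at least $4(d_++1-\gamma)$. They are approximable by means of logarithmic cut-off functions. Lemma \ref{lemma:dimension} and its mirror now give
\[
I+1\geq\max\{d_+,d_-\}+1-\gamma ,
\]
and by (\ref{eq:degrees}) this is the required inequality.

If $\Sigma$ is nonorientable, we count solutions on the orientable double cover. The bounded solutions there split into those which are even and those which are odd under the deck transformation. Multiplication by $N$ exchanges the two spaces, by (\ref{eq:DN}). So half of the solutions descend to $\Sigma$, where Lemma \ref{lemma:dimension} applies. Both $\sum(m_l+1)$ and $\int K^\perp\,da$ are doubled on the cover, and we obtain the same inequality.
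\end{proof}

\section{Stability in conformally flat PIC manifolds}\label{section:pic}

In this section we prove Theorem \ref{thm:D}. Let $\Sigma$ be a closed minimal surface in $(M,g)$. Since $M$ is simply connected and locally conformally flat, it has a conformal immersion into $\mathbb S^4$ \cite{K}. We compose this with stereographic projection from a point which is not in the image of $\Sigma$. This gives an immersion $f:\Sigma\to\HH$, and near each point of the surface we have $g=e^{2\phi}|dx|^2$. Here $\phi$ is a function on a neighborhood of the surface in $M$, so that its derivatives of all orders are well defined along $\Sigma$.

All norms and derivatives below are Euclidean, and we write $dm=e^{2\phi}da$ for the area element of $g$. The scalar curvature of $g$ is
\[
\Scal=-6e^{-2\phi}(\Delta\phi+|\nabla\phi|^2),
\]
where $\nabla$ and $\Delta$ are those of $\R^4$. Differentiating the area of $f+tX$ once and twice, we obtain the minimal surface equation
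\begin{equation}\label{eq:first}
\int_\Sigma\big(\dv X+2\ip{\nabla\phi}X\big)\,dm=0
\end{equation}
and the second variation
\[
Q_g(X)=\int_\Sigma\Big(q(X,X)+4\ip{\nabla\phi}X\dv X+4\ip{\nabla\phi}X^2+2\nabla^2\phi(X,X)\Big)\,dm .
\]

We define
\[
D_\phi u=Du+\overline{\nabla\phi}\,u,\qquad D'_\phi w=D'w+(\nabla\phi)\,w .
\]
These operators are exchanged when $f$ is replaced by $\bar f$. Taking $X=u\bar w$ in (\ref{eq:first}) and using (\ref{eq:div}), we find that
\begin{equation}\label{eq:adjoint2}
\int_\Sigma\ip{D_\phi u}w\,dm=-\int_\Sigma\ip u{D'_\phi w}\,dm .
\end{equation}

\begin{lemma}\label{lemma:trace2}
For $y=1$ or $y=f-x_0$, and any smooth $u:\Sigma\to\HH$,
\[
\sum_vQ_g(uvy)=\int_\Sigma|y|^2\Big(2|D_\phi u|^2-\tfrac13\Scal\,e^{2\phi}|u|^2\Big)\,dm .
\]
\end{lemma}

\begin{proof}
Let $X^v=uvy$ and let $\lambda$ be as in the proof of Lemma \ref{lemma:trace}. The four vectors $X^v$ are orthogonal and have length $|u||y|$. Therefore
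\[
\sum_v\Big(4\ip{\nabla\phi}{X^v}^2+2\nabla^2\phi(X^v,X^v)\Big)=|u|^2|y|^2\big(4|\nabla\phi|^2+2\Delta\phi\big).
\]
We also have $\ip{\nabla\phi}{X^v}=\ip v{\bar u(\nabla\phi)\bar y}$ and $\dv X^v=\ip v{\overline{Du}\,\bar y+2\lambda\bar u}$, so that
\[
\sum_v\ip{\nabla\phi}{X^v}\dv X^v=|y|^2\ip{\overline{\nabla\phi}\,u}{Du}+2\lambda|u|^2\ip{\nabla\phi}y .
\]
Adding these to (\ref{eq:pointwise}), we see that the sum of the four integrands is
\[
2|y|^2\Big(|D_\phi u|^2+(\Delta\phi+|\nabla\phi|^2)|u|^2\Big)+4\lambda\Big(\dv(|u|^2y)+2\ip{\nabla\phi}{|u|^2y}\Big).
\]
The last term has integral zero by (\ref{eq:first}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Suppose that $\Sigma$ is stable. Since $\Sigma$ is compact and $\Scal>0$, Lemma \ref{lemma:trace2} gives a constant $C$ such that
\begin{equation}\label{eq:gap}
\|yu\|_{L^2}\leq C\|y\,D_\phi u\|_{L^2}
\end{equation}
for all smooth $u$. The mirror of this inequality, with $y=1$, shows that $D'_\phi$ has no kernel.

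Now fix $p\in\Sigma$ and take $y=f-f(p)$. Choose a smooth function $w_0$, supported in a small disk about $p$ on which $f$ is injective, with $w_0(p)=1$ and $D'_\phi w_0(p)=0$. This is possible because we may prescribe the first derivatives of $w_0$ at $p$. Put $\eta=D'_\phi w_0$. Then $\eta/|y|$ is bounded, so by (\ref{eq:gap}),
\[
\Big|\int_\Sigma\ip u\eta\,dm\Big|\leq C'\|y\,D_\phi u\|_{L^2}.
\]
As in Lemma \ref{lemma:solve}, now using (\ref{eq:adjoint2}), there is a smooth $w$ with $w/|y|\in L^2$ and $D'_\phi w=-\eta$. The integrability of $|w|^2/|y|^2$ forces $w(p)=0$. Thus $W=w+w_0$ satisfies $D'_\phi W=0$ and $W(p)=1$. This contradiction completes the proof.
\end{proof}

\begin{remark}
Passing to the universal covering, we see that a closed stable minimal surface in any locally conformally flat PIC four-manifold contains a loop which is not contractible in the ambient manifold.
\end{remark}

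\end{document}
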